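\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Periodic sine-Gordon waves perturbed by noise]{On the long-time fate of periodic sine-Gordon waves perturbed by noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We perturb a periodic traveling wave of the sine-Gordon equation by thermal noise along the whole line and follow the nonlinear evolution for infinite time. We prove that the space-time mean of the potential energy converges almost surely, and we compute its limit as the noise vanishes. For subluminal rotational waves the limit is the mean potential energy of the wave. For the three unstable types it is strictly smaller, and the deficit is a Dirichlet integral over the complement of the Lax spectrum. These results come from a relaxation theorem for stationary ergodic data with noise of any strength, which derives the equation of state of soliton gas theory from the dynamics, out of equilibrium.
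\end{abstract}

\maketitle

\section{Introduction}

The sine-Gordon equation
\begin{equation}\label{sg}
u_{tt}-u_{xx}+\sin u=0,\qquad x\in\R,\quad t\ge0,
\end{equation}
has traveling waves $u=f(x-ct)$, $c^2\ne1$, whose profiles satisfy
\begin{equation}\label{pend}
\tfrac12(c^2-1)(f')^2+1-\cos f=E.
\end{equation}
Apart from equilibria and separatrices, the profiles are periodic modulo $2\pi$. A wave is \emph{subluminal} if $c^2<1$ and \emph{superluminal} if $c^2>1$. It is \emph{librational} if $0<E<2$ and \emph{rotational} otherwise. Jones, Marangell, Miller and Plaza \cite{JMMP}, correcting an argument of Scott \cite{Sc}, proved that the subluminal rotational waves are spectrally stable and that the other three types are unstable.

The perturbations considered in \cite{JMMP} do not decay in $x$, so they cannot be expected to disperse. This paper asks what such a perturbation eventually does to the wave. The waves are stationary states of a conservative system, and it is not evident that a very small perturbation leaves any lasting trace on averaged quantities.

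\begin{definition}
A \emph{signal} is a random pair $(u_0,v_0)\in H^1_{\rm loc}\times L^2_{\rm loc}$ such that $(e^{iu_0},u_0',v_0)$ is stationary and ergodic under translations and $\EE\int_0^1(u_0'^2+v_0^2)\,dx<\infty$. Let $W_1,W_2$ be independent two-sided Brownian motions, independent of the signal, and let $X$ be the stationary solution of $dX=-X\,dx+dW_1$. For $\eps>0$, the \emph{noisy solution} is the solution of \eqref{sg} with
\begin{equation}\label{data}
u(x,0)=u_0(x)+\eps X(x),\qquad u_t(x,0)=v_0(x)+\eps W_2'(x).
\end{equation}
A deterministic pair with $(e^{iu_0},u_0',v_0)$ periodic becomes a signal, called \emph{periodic}, after a uniformly distributed shift.
\end{definition}

The noise in \eqref{data} is the thermal equilibrium of the linear Klein-Gordon field at temperature $\eps^2$.

\begin{definition}
The function $\cos u$ has \emph{long-time mean} $\mu$ if, for every bounded rectangle $\mathcal R\subset\R\times[0,\infty)$ of positive area, the average of $\cos u$ over $T\mathcal R$ tends to $\mu$ as $T\to\infty$.
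\end{definition}

The mean potential energy is then $1-\mu$. The property is unaffected by translations, and the noise is stationary, so the random shift of a periodic signal may be omitted in statements about $\mu$. Brackets $\langle\cdot\rangle$ denote the average over a period.

\begin{theorem}\label{main}
Let the signal be a periodic traveling wave $(f,-cf')$. For each $\eps>0$, almost surely, $\cos u$ has a deterministic long-time mean $\mu_\eps$. The limit $\mu_*=\lim_{\eps\to0}\mu_\eps$ exists, and
\begin{enumerate}
\item[(a)] $\mu_*=\langle\cos f\rangle$ for subluminal rotational waves;
\item[(b)] $\mu_*=0>\langle\cos f\rangle$ for superluminal rotational waves;
\item[(c)] $\mu_*>\langle\cos f\rangle$ for librational waves of every speed.
\end{enumerate}
In all cases $\mu_*$ is given by the linear Dirichlet problem of Proposition~\ref{weak}, and $\mu_*-\langle\cos f\rangle$ equals the Dirichlet integral \eqref{gap}.
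\end{theorem}

Thus each instability of \cite{JMMP} permanently removes a definite amount of potential energy, and this amount does not tend to zero with the noise.

The existence of $\mu_\eps$ requires neither periodicity nor smallness. Put $\xi=(x+t)/2$, $\eta=(x-t)/2$ and $S(u)=\sigma_3\cos u+\sigma_1\sin u$, where $\sigma_j$ are the Pauli matrices. Equation \eqref{sg}, that is $u_{\xi\eta}=\sin u$, is the compatibility condition of the Lax system
\begin{equation}\label{lax}
\psi_\xi=-\frac i2(\lambda\sigma_3+u_\xi\sigma_2)\psi,\qquad \psi_\eta=\frac{i}{2\lambda}S(u)\psi .
\end{equation}
We take $\lambda$ in the upper half-plane $\C_+$. Let $\Phi(Q,Q';\lambda)\in SL_2(\C)$ transport solutions from the point $Q'$ of the $(x,t)$-plane to the point $Q$, and set
\[
D(Q,Q';\lambda)=\log\|\Phi(Q,Q';\lambda)\|,\qquad \beta_+=\tfrac12\Im\lambda,\qquad \beta_-=\tfrac12\Im(-1/\lambda).
\]
The \emph{spatial exponent} $\gamma(\lambda)=\lim_{x\to\infty}D((x,0),(0,0);\lambda)/x$ is a deterministic subharmonic function. It is computed from the initial data and is conserved by the flow.

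\begin{definition}\label{flux}
A \emph{flux} for $\gamma$ is a function $H$ on $\C_+$ such that $\ell_\pm=\gamma\pm H$ are subharmonic, $0\le\ell_\pm\le\beta_\pm$, and, as measures,
\begin{equation}\label{eos}
\gamma\,\Delta H=H\,\Delta\gamma .
\end{equation}
\end{definition}

\begin{theorem}\label{relax}
For every signal and every $\eps>0$, the exponent $\gamma$ has exactly one flux $H$. For each $\lambda\in\C_+$, almost surely,
\begin{equation}\label{shape}
\lim_{T\to\infty}\frac1T D\big((Tx,Tt),(Ty,0);\lambda\big)=|(x-y)\gamma(\lambda)+tH(\lambda)|
\end{equation}
locally uniformly in $x,y\in\R$ and $t\ge0$. Almost surely, $\cos u$ has the long-time mean
\begin{equation}\label{mu}
\mu=\lim_{\kappa\to\infty}2\kappa\,(\gamma-H)(i\kappa).
\end{equation}
\end{theorem}

\begin{remark}
The functions $\gamma$ and $H$ generate the mean conserved densities and their mean currents. The measure $\Delta\gamma/2\pi$ plays the role of a density of solitons, and $-H/\gamma$ is their velocity, which never exceeds the speed of light. We do not prove that the law of the solution converges, and the averaging in time is essential to our method.
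\end{remark}

The statistical regime that follows a noise-induced modulational instability is a basic example of Zakharov's \emph{integrable turbulence} \cite{Za}. For the focusing nonlinear Schr\"odinger equation, Agafontsev and Zakharov \cite{AZ1,AZ2} observed numerically that the mean energies settle at new values. This was explained by modeling the late state as a soliton gas \cite{Ge,Co}. Such models use El's equation of state \cite{El,ET}, which also underlies generalized hydrodynamics \cite{BCDF,CDY,KB}. Equation \eqref{eos} is a differential form of it. Its solvability was studied by potential theory in \cite{KT}, and effective velocities were justified for the Toda lattice in thermal equilibrium in \cite{Ag}. Rigorous nonlinear results on extended waves have concerned localized perturbations: see \cite{BM} for an unstable background and \cite{BGR,BR} for stable ones. To our knowledge, no long-time mean has previously been derived from the dynamics for a modulational instability driven by noise on the line.

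Our main step is to show that the transport matrices along the two upper sides of a characteristic triangle do not cancel. A cancellation at $n$ values of $\lambda$ has a probabilistic cost proportional to $n$, whereas the entropy of the data does not depend on $n$. Comparing with an invariant reference measure is a standard device in hydrodynamic limits. Here the comparison is a local version of the invariance of the Gibbs measure, due to McKean and Vaninsky \cite{MV}. The use of subharmonicity for Lyapunov exponents goes back to Herman and to Craig and Simon \cite{CS}.

In \S\ref{s2} we set up the Lax system for rough solutions and study fluxes. In \S\ref{s3} we prove the absence of cancellation and two lower bounds for $\gamma$. Theorems~\ref{relax} and~\ref{main} are proved in \S\ref{s4}. In \S\ref{s5} we obtain closed formulas for spatially uniform waves. The appendix contains the change of measure.

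\section{The Spectral Problem}\label{s2}

\subsection{Solutions and transport matrices}
Let $G$ be a primitive of $u_t(\cdot,0)$. If $u(\cdot,0)$ and $G$ are continuous, then d'Alembert's integral equation for \eqref{sg} has a unique continuous solution in the whole plane. It depends continuously on $(u(\cdot,0),G)$ in the locally uniform topology, because $\sin$ is Lipschitz. This defines the noisy solution.

Let $R(u)=e^{-iu\sigma_2/2}$ be the rotation through $u/2$, so that $S(u)=R(u)\sigma_3R(u)^{-1}$. The second equation of \eqref{lax} has continuous coefficients. So does the first after the substitution $\psi=R(u)\tilde\psi$, which gives
\begin{equation}\label{gauge}
\tilde\psi_\xi=-\tfrac i2\lambda S(-u)\tilde\psi .
\end{equation}
On the initial line the system reads
\begin{equation}\label{xeq}
\psi_x=-\tfrac i4\big(\lambda\sigma_3-\lambda^{-1}S(u)+P'\sigma_2\big)\psi,\qquad P=u(\cdot,0)+G,
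\end{equation}
and the substitution $\psi=R(P/2)\tilde\psi$ removes $P'$. These transports depend continuously on the data. By approximation with smooth solutions, $\Phi$ is independent of the path. It is holomorphic in $\lambda$ and satisfies $\Phi(-\bar\lambda)=\overline{\Phi(\lambda)}$, so it is real for $\lambda=i\kappa$.

Let $Y$ be a nonzero vector or matrix solution, with Euclidean norm $|Y|$. Write $\varphi=\log|Y|$ and $YY^*/|Y|^2=\frac12(I+n\cdot\sigma)$, where $n\in\R^3$, $|n|\le1$. The Hermitian parts of the coefficients in \eqref{lax} give
\begin{equation}\label{growth}
\varphi_\xi=\beta_+n_3,\qquad \varphi_\eta=\beta_-(n_3\cos u+n_1\sin u).
\end{equation}
Consequently
\begin{equation}\label{lip}
0\le D(Q,Q';\lambda)\le\beta_+|\xi-\xi'|+\beta_-|\eta-\eta'|.
\end{equation}

The function $D$ is subharmonic in $\lambda$. For fixed $\lambda$, $2D$ is the distance between two points of the hyperbolic space $SL_2(\C)/SU(2)$. Hence $D$ is symmetric and obeys the triangle inequality. It also obeys the four-point inequality \cite[Ch.~III.H]{BH}: with $D_{jk}=D(Q_j,Q_k;\lambda)$ and an absolute constant $C$,
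\begin{equation}\label{four}
D_{12}+D_{34}\le\max(D_{13}+D_{24},\,D_{14}+D_{23})+C.
\end{equation}

For points on the initial line we write $D(a,b)$. By Kingman's theorem $\gamma=\inf_m\EE D(0,m)/m$. This is a decreasing limit along $m=2^j$, so $\gamma$ is subharmonic. For each $\lambda$, almost surely,
\begin{equation}\label{lln}
D(Ta,Tb)/T\to\gamma\,|b-a|\qquad\text{for all }a,b\in\R .
\end{equation}
The upper bound follows by cutting into blocks of length $m$ and applying the ergodic theorem. For the lower bound when $\gamma>0$, use the Oseledets solution, which has $\log|\psi(x)|=\gamma x+o(|x|)$ as $x\to\pm\infty$.

\subsection{Fluxes}
We use two standard facts on locally bounded subharmonic functions.

\smallskip\noindent\textbf{Compactness} \cite[Thm.~4.1.9]{Ho2}. A locally uniformly bounded sequence $a_j$ has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function $a$. Along it, $\limsup\sup_Ka_j\le\sup_Ka$ for every compact set $K$, in particular for a single point.

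\smallskip\noindent\textbf{Locality} \cite[Ch.~3]{GZ}. One has $\Delta\max(a,b)=\Delta a$ on the set $\{a>b\}$, and $\Delta\max(a,b)\ge\mathbf 1_{\{a>b\}}\Delta a+\mathbf 1_{\{a\le b\}}\Delta b$.

\smallskip
Recall also that subharmonic functions which agree almost everywhere agree everywhere.

\begin{lemma}\label{unique}
\begin{enumerate}
\item[(i)] A function $\gamma$ has at most one flux.
\item[(ii)] Suppose that $\ell_\pm=\gamma\pm H$ are subharmonic with $0\le\ell_\pm\le\beta_\pm$. Suppose also that $|H-y\gamma|$ agrees almost everywhere with a subharmonic function for every rational $y\in[-1,1]$. Then $H$ is a flux.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $w=H_1-H_2$ be the difference of two fluxes. Then $\gamma\Delta w=w\Delta\gamma$. On $\{w>0\}$ we have $\gamma>0$, so $\Delta w\ge0$ there. Locality, applied to $\gamma+H_1$ and $\gamma+H_2$, gives $\Delta w^+\ge\mathbf 1_{\{w>0\}}\Delta w\ge0$. Moreover $|w|\le\min(\beta_+,\beta_-)$, which tends to zero at every boundary point of $\C_+$, including $0$ and $\infty$. The maximum principle gives $w\le0$ almost everywhere. By symmetry $w=0$.

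(ii) Since $|\Delta H|\le\Delta\gamma$, we may write $\Delta H=v\,\Delta\gamma$ with $|v|\le1$. We have $H-y\gamma=a-b$, where $a=\frac12(1-y)\ell_+$ and $b=\frac12(1+y)\ell_-$ are subharmonic. Also $|a-b|=2\max(a,b)-a-b$. By locality, $\Delta\gamma$-almost everywhere, $v\ge y$ on $\{H>y\gamma\}$ and $v\le y$ on $\{H<y\gamma\}$. Varying $y$ gives $v=H/\gamma$ on $\{\gamma>0\}$. On $\{\gamma=0\}$ both sides of \eqref{eos} vanish.
\end{proof}

\section{Fundamental Properties of the Transport Matrices}\label{s3}

\subsection{Absence of cancellation}
Consider a characteristic triangle whose base, on the initial line, has length $2\tau\ge2$. Translate it so that its left foot is $(\xi,\eta)=(0,0)$. Its apex is then $(\tau,0)$ and its right foot is $(\tau,\tau)$. Using $(\xi,\eta)$ as the arguments of $u$, put
\[
u_*=u(0,0),\qquad A(s)=u(s,0)-u_*,\qquad \hat B(s)=u(\tau,s)-u(\tau,0),\qquad 0\le s\le\tau .
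\]
Let $K_+$ be the transport from the left foot to the apex, and $K_-$ the transport from the apex to the right foot. Then $K_-K_+$ is the transport along the base. The \emph{defect} of the triangle is
\[
\delta(\lambda)=\log\|K_+\|+\log\|K_-\|-\log\|K_-K_+\|\ge0 .
\]
It is a function of $(u_*,A,\hat B)$.

Call the data on the base \emph{free} if $u_*$ is fixed and the increments of $u|_{t=0}$ and $G$ are independent Brownian motions of variance $\eps^2$ per unit of $x$. Let $\mathbb W$ be the law under which $A,\hat B$ are independent Brownian motions of variance $\eps^2$ per unit of $s$.

\begin{lemma}\label{dom}
For free data, the law of $(A,\hat B)$ is at most $e^{4\tau/\eps^2}\,\mathbb W$.
\end{lemma}

The proof is in the appendix.

\begin{lemma}\label{hypo}
Let $\lambda_1,\dots,\lambda_n$ be distinct points of the open first quadrant. Then
\[
\EE_{\mathbb W}\exp\sum_{j=1}^n\delta(\lambda_j)\le C(\eps,\lambda_1,\dots,\lambda_n),
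\]
uniformly in $\tau\ge1$ and $u_*$.
\end{lemma}

\begin{proof}
Write $K_+=K_1K_2$, where $K_1$ is the transport over $\tau-1\le\xi\le\tau$. Under $\mathbb W$, $K_1$ is the value at time one of the Stratonovich flow
\[
dK=-\tfrac i2(\lambda\sigma_3\,ds+\sigma_2\circ dA)K,\qquad K(0)=I.
\]
It is independent of $K_2$ and $\hat B$. At $\lambda=0$ it equals $R(A(\tau)-A(\tau-1))$. Next, $K_-=R(u(\tau,0))K_3R(u(\tau,0))^{-1}$, where $K_3$ depends only on $\hat B$. Therefore
\[
\|K_-K_+\|=\|K_3R(u(\tau-1,0))^{-1}\,\Gamma K_2\|,\qquad \Gamma(\lambda)=K_1(0)^{-1}K_1(\lambda).
\]
Taking leading singular vectors, we obtain unit vectors $e,e'$, depending on $\lambda$ but independent of $\Gamma$, such that $\|K_-K_+\|\ge\|K_-\|\,\|K_2\|\,|e^*\Gamma e'|$. Since $\|K_1\|\le e^{\beta_+}$,
\begin{equation}\label{defbound}
e^{\delta(\lambda)}\le e^{\beta_+}|e^*\Gamma(\lambda)e'|^{-1}.
\end{equation}

Consider the joint flow $(K_1(0),K_1(\lambda_1),\dots,K_1(\lambda_n))$ on $SO(2)\times SL_2(\C)^n$. Its drift is $Z_0=(0;(-i\lambda_j\sigma_3/2)_j)$, and its noise direction $Z_1$ is a real multiple of $(i\sigma_2;(i\sigma_2)_j)$. For $k\ge1$, $(\operatorname{ad}Z_0)^kZ_1$ is a nonzero real multiple of $(0;(\lambda_j^k\,i\sigma_1)_j)$ if $k$ is odd, and of $(0;(\lambda_j^k\,i\sigma_2)_j)$ if $k$ is even.

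The $2n$ numbers $\lambda_j^2,\bar\lambda_j^2$ are distinct. Hence real polynomials take arbitrary complex values at $\lambda_1^2,\dots,\lambda_n^2$. It follows that the elements $(\operatorname{ad}Z_0)^kZ_1$, $k\ge0$, generate the whole real Lie algebra. Under this condition H\"ormander's theorem \cite{Ho1,IK} states that the law at time one has a smooth density with respect to Haar measure. The support is compact, so the density is bounded.

Thus $(\Gamma(\lambda_j))_j$ has a bounded, compactly supported density on $SL_2(\C)^n$. The function $|e^*\Gamma e'|^{-1}$ is locally integrable on $SL_2(\C)$, uniformly in $e,e'$. The lemma now follows from \eqref{defbound} by conditioning on $K_2$ and $\hat B$.
\end{proof}

\begin{proposition}\label{nocancel}
Fix $x\in\R$ and $t>0$, and let $\delta_T$ be the defect of the noisy solution for the triangle with apex $(Tx,Tt)$ in the $(x,t)$-plane. Almost surely, $\delta_T/T\to0$ in $L^1_{\rm loc}(\C_+)$ as $T\to\infty$ through the integers.
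\end{proposition}

\begin{proof}
Here $\tau=Tt$. Put $F_1=u_0'-\eps X$ and $F_2=v_0$, and define, integrating over the base,
\[
\Lambda_T=\frac1\eps\int(F_1\,dW_1+F_2\,dW_2)+\frac1{2\eps^2}\int(F_1^2+F_2^2)\,dx .
\]
Condition on the signal and on the value of $X$ at the left foot. By Girsanov's theorem, the data are free under $e^{-\Lambda_T}\PP$. By the ergodic theorem there is a constant $C_1$ such that almost surely $\Lambda_T\le C_1\tau$ for all large $T$.

Let $C_0=C_1+4\eps^{-2}+1$, and fix distinct $\lambda_1,\dots,\lambda_n$ in the open first quadrant. Lemmas~\ref{dom} and~\ref{hypo} and Chebyshev's inequality give
\[
\PP\Big(\Lambda_T\le C_1\tau,\ \sum_j\delta_T(\lambda_j)>C_0\tau\Big)\le C(\eps,\lambda_1,\dots,\lambda_n)\,e^{-\tau}.
\]
By the Borel--Cantelli lemma, $\limsup_T\sum_j\delta_T(\lambda_j)/\tau\le C_0$ almost surely. By Fubini's theorem this holds, almost surely, for almost every $n$-tuple.

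Let $\mathcal B$ be a compact subset of the closed first quadrant contained in $\C_+$. The functions $\delta_T/\tau$ are bounded on $\mathcal B$ by \eqref{lip}. Integrating over $\mathcal B^n$ gives
\[
\limsup_{T\to\infty}\frac1\tau\int_{\mathcal B}\delta_T\le\frac{C_0|\mathcal B|}{n}.
\]
The constant $C_0$ does not depend on $n$, so the left side is zero. The symmetry $\lambda\mapsto-\bar\lambda$ covers the second quadrant.
\end{proof}

\subsection{Lower bounds for the spatial exponent}
For $\lambda=i\kappa$ the system is real. Writing $\psi=|\psi|(\cos\theta,\sin\theta)^{\mathsf T}$ in \eqref{xeq}, we find
\begin{equation}\label{angle}
\theta_x=-\tfrac\kappa4\sin2\theta+\tfrac14P'+O(\kappa^{-1}),\qquad (\log|\psi|)_x=\tfrac\kappa4\cos2\theta+O(\kappa^{-1}).
\end{equation}

\begin{lemma}\label{block}
There is an absolute constant $C$ such that, for $m\ge1$ and $\kappa>0$,
\[
m\,\gamma(i\kappa)\ge\EE D(0,m;i\kappa)-C\big(1+\kappa+\kappa^{-1}+\log(1+\eps^{-1})\big).
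\]
\end{lemma}

\begin{proof}
Let $\psi(0)=(1,0)^{\mathsf T}$, $j\ge1$ and $k=(\kappa+\kappa^{-1})/4$. Let $\theta_*$ be the angle of a most expanded input vector for the transport over $[jm,(j+1)m]$. Then
\begin{equation}\label{step}
\log\frac{|\psi((j+1)m)|}{|\psi(jm)|}\ge D(jm,(j+1)m)+\log|\cos(\theta(jm)-\theta_*)|.
\end{equation}

Condition on everything except the standard Gaussian variable $Z=W_2(jm)-W_2(jm-1)$. The Brownian bridge on $[jm-1,jm]$ is included in the conditioning. This fixes $\theta_*$, and varying $Z$ adds a constant to $P'$ on $[jm-1,jm]$. Variation of constants and \eqref{growth} give
\[
\frac{\partial\theta(jm)}{\partial Z}=\frac\eps4\int_{jm-1}^{jm}\frac{|\psi(x)|^2}{|\psi(jm)|^2}\,dx\in\Big[\frac\eps4e^{-2k},\frac\eps4e^{2k}\Big].
\]
Hence $\theta(jm)$ modulo $\pi$ has a conditional density bounded by $C(1+\eps^{-1})e^{4k}$. Since $|\cos|^{-1/2}$ is locally integrable, Jensen's inequality bounds the expectation of the last term in \eqref{step} from below by $-C(1+k+\log(1+\eps^{-1}))$. Now sum over $j$.
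\end{proof}

For a periodic signal of period $L$, let $M(\lambda)$ be the monodromy matrix of \eqref{xeq} without noise. Let $\gamma_0$ be $L^{-1}$ times the logarithm of its spectral radius. When the dependence on the noise matters we write $\gamma_\eps$ for $\gamma$.

\begin{lemma}\label{lower}
\begin{enumerate}
\item[(i)] For every signal and $\eps>0$, $\gamma(i\kappa)/\kappa\to\frac14$ as $\kappa\to\infty$. The same holds for $\gamma_0$.
\item[(ii)] For a periodic signal, $\limsup_{\eps\to0}\gamma_\eps\le\gamma_0$ on $\C_+$, and $\gamma_\eps(i\kappa)\to\gamma_0(i\kappa)$ for all $\kappa>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The upper bound is \eqref{lip}. Fix $m$ and a small $\alpha>0$, and choose a smooth $\tilde P$ within $\alpha$ of $P$ on $[0,m]$. By \eqref{angle}, for large $\kappa$ the inequality $|\theta-(P-\tilde P)/4|\le\alpha$ propagates forward. Starting from $\theta(0)=0$ we get $|\theta|\le2\alpha$. Thus $D(0,m;i\kappa)/\kappa\to m/4$, boundedly. Lemma~\ref{block} gives $\liminf\gamma(i\kappa)/\kappa\ge\frac14-C/m$, and $m$ is arbitrary. For $\gamma_0$ the same invariance holds on the entire half-line, because $\tilde P'$ can be taken periodic.

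(ii) The first claim follows from $\gamma_\eps\le\EE D(0,m)/m$ by letting $\eps\to0$ and then $m\to\infty$. For the second we may assume $\gamma_0(i\kappa)>0$. Take $m=L\lfloor\eps^{-1/2}\rfloor$. With probability tending to one, $|\eps X|$ and the oscillation of $\eps W_2$ are below $\eps^{1/2}$ on every period in $[0,m]$. All the period matrices are then uniformly close to the hyperbolic matrix $M(i\kappa)$ and preserve a common expanding cone. Hence $\EE D(0,m)\ge m(\gamma_0-o(1))$. Since $\log(1/\eps)/m\to0$, Lemma~\ref{block} completes the proof.
\end{proof}

\section{Relaxation and the Fate of Periodic Traveling Waves}\label{s4}

\subsection{Noise of fixed strength}

\begin{proof}[Proof of Theorem~\ref{relax}]
By \eqref{lip} it suffices to treat rational points and integers $T$. Fix $Q=(x,t)$ with $t>0$. For rational $y\in[-1,1]$ put $Q_y=(x+yt,0)$ and
\[
D^T_y(\lambda)=\frac{D(TQ,TQ_y;\lambda)}{Tt}.
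\]

\emph{Identification of the limit.} Almost surely, the conclusion of Proposition~\ref{nocancel} holds and \eqref{lln} holds for almost every $\lambda$. Fix such a sample. Every sequence $T\to\infty$ has a subsequence along which each $D^T_y$ converges, in $L^1_{\rm loc}$ and almost everywhere, to a subharmonic function $D_y$. Proposition~\ref{nocancel} gives $D_{-1}+D_1=2\gamma$. Write $D_{-1}=\gamma+H$ and $D_1=\gamma-H$. Then $0\le\gamma\pm H\le\beta_\pm$ by \eqref{lip}.

Apply \eqref{four} to $TQ_{-1},TQ_1,TQ,TQ_y$. In the limit, almost everywhere,
\[
2\gamma+D_y\le\max\big((1+y)\gamma+D_1,\ (1-y)\gamma+D_{-1}\big)=2\gamma+|H-y\gamma| .
\]
The triangle inequality gives $D_y\ge|D_{-1}-(1+y)\gamma|=|H-y\gamma|$. So $|H-y\gamma|$ agrees almost everywhere with the subharmonic function $D_y$. By Lemma~\ref{unique}, $H$ is the unique flux for $\gamma$. It is therefore independent of the sample, the subsequence and $Q$. We conclude that almost surely
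\begin{equation}\label{L1}
D^T_{-1}\to\ell_+,\qquad D^T_1\to\ell_-\qquad\text{in }L^1_{\rm loc}(\C_+).
\end{equation}

\emph{Convergence at a given $\lambda$.} By \eqref{L1} and compactness, $\limsup D^T_{\mp1}(\lambda)\le\ell_\pm(\lambda)$. By the triangle inequality and \eqref{lln}, almost surely $\liminf(D_{-1}^T+D_1^T)(\lambda)\ge2\gamma(\lambda)$. Hence both terms converge. The four-point argument above, applied at this $\lambda$, gives \eqref{shape} when the point on the initial line lies between the two feet. If it lies outside, the triangle inequalities through the two feet give matching upper and lower bounds.

\emph{The mean of $\cos u$.} Fix $\mathcal R$, and choose $y$ such that $x-t>y$ on $\mathcal R$. Take $\lambda=i\kappa$ with $\kappa$ a positive integer, and apply \eqref{growth} to the matrix solution $\Phi(\cdot,(Ty,0);i\kappa)$. By \eqref{shape}, the rescaled function $\varphi(Tx,Tt)/T$ converges uniformly on $\mathcal R$ to $(x-y)\gamma+tH$. Thus the averages of $\varphi_\xi$ and $\varphi_\eta$ over $T\mathcal R$ tend to $\ell_+$ and $\ell_-$. Equivalently, the average of $n_3$ tends to $2\ell_+/\kappa$, and the average of $n_3\cos u+n_1\sin u$ tends to $2\kappa\ell_-$. Now
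\[
|n_3\cos u+n_1\sin u-\cos u|\le|n-(0,0,1)|\le(2-2n_3)^{1/2}.
\]
By Jensen's inequality, every limit point $\mu$ of the averages of $\cos u$ satisfies
\begin{equation}\label{est}
|\mu-2\kappa\ell_-(i\kappa)|\le\big(2-4\ell_+(i\kappa)/\kappa\big)^{1/2}.
\end{equation}
This holds, almost surely, for any given $\kappa>0$. Since $\ell_+\ge2\gamma-\beta_-$, Lemma~\ref{lower}(i) shows that the right side tends to zero as $\kappa\to\infty$. So the limit point is unique and is given by \eqref{mu}.
\end{proof}

\subsection{Vanishing noise}
For a periodic signal, let $\Sigma=\{\lambda\in\C_+:\operatorname{tr}M(\lambda)\in[-2,2]\}$ be the Lax spectrum in $\C_+$, and let $\Omega=\C_+\setminus\Sigma$. The function $\gamma_0$ is continuous. It vanishes on $\Sigma$ and is positive and harmonic in $\Omega$.

\begin{proposition}\label{weak}
For any periodic signal there is a unique function $H_*$ which is continuous in $\C_+$, harmonic in $\Omega$, zero on $\Sigma$, and satisfies $0\le\gamma_0\pm H_*\le\beta_\pm$. As $\eps\to0$, the flux $H_\eps$ of $\gamma_\eps$ tends to $H_*$ in $L^1_{\rm loc}$, and
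\begin{equation}\label{mustar}
\mu_\eps\to\mu_*=\lim_{\kappa\to\infty}2\kappa\,(\gamma_0-H_*)(i\kappa).
\end{equation}
\end{proposition}

\begin{proof}
The difference of two such functions is harmonic in $\Omega$, zero on $\Sigma$ and bounded by $\min(\beta_+,\beta_-)$. Hence it vanishes.

Along a subsequence, $\gamma_\eps\pm H_\eps$ converge in $L^1_{\rm loc}$ to subharmonic functions $\ell^*_\pm$ with $0\le\ell_\pm^*\le\beta_\pm$. Put $\tilde\gamma=(\ell_+^*+\ell_-^*)/2$. By Lemma~\ref{lower}(ii) and compactness, $\tilde\gamma\le\gamma_0$, with equality on the imaginary axis.

Every component of $\Omega$ meets that axis. Otherwise it would lie in a quadrant, where $\gamma_0=O(|\lambda|+|\lambda|^{-1})$, and the Phragm\'en--Lindel\"of principle would force $\gamma_0=0$ on it. The function $\gamma_0-\tilde\gamma$ is nonnegative and superharmonic in $\Omega$, so it vanishes by the strong minimum principle.

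Thus $\ell_+^*+\ell_-^*=2\gamma_0$. Both summands are therefore harmonic in $\Omega$ and tend to zero at $\Sigma$. So $H_*=(\ell_+^*-\ell_-^*)/2$ has the stated properties, and uniqueness gives convergence of the whole family.

At $\lambda=i\kappa$ we have $\limsup(\gamma_\eps\pm H_\eps)\le\ell_\pm^*$ and the sum converges, so each term converges. Let $\eps\to0$ and then $\kappa\to\infty$ in \eqref{est}. Using Lemma~\ref{lower}(i) for $\gamma_0$, we obtain \eqref{mustar}.
\end{proof}

We keep the notation $\ell_\pm^*=\gamma_0\pm H_*$. We will use the following consequence of the maximum principle:
\begin{equation}\label{sep}
\begin{gathered}
\ell_-^*=0\text{ on any component of $\Omega$ bounded away from }0,\\
\ell_+^*=0\text{ on any bounded component of }\Omega.
\end{gathered}
\end{equation}

\subsection{The four types of waves}
Let $u=f(z)$, $z=x-ct$, be the unperturbed wave, of period $L$. Along each line $z=\text{const}$, the Lax system has the constant coefficient matrix
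\[
W(z)=-\tfrac i4\big((1+c)\lambda\sigma_3+(1-c)\lambda^{-1}S(f)+(1-c^2)f'\sigma_2\big).
\]
By path independence, the matrices $W(z)$ are conjugate to each other by the transport in $x$, and $W(0)$ commutes with $M$. Put $s=\operatorname{sgn}(1-c^2)$ and $r^2=|1-c|/|1+c|$. By \eqref{pend}, the eigenvalues $\pm\nu$ of $W$ satisfy
\begin{equation}\label{nu}
16\nu^2=-(1+c)^2(w^2+b),\qquad w=\lambda+\frac{r^2}\lambda,\qquad b=2r^2\big(s(1-E)-1\big).
\end{equation}
For rotational waves $b>0$, and for librational waves $-4r^2<b<0$.

For $\lambda\in\Omega$, let $\nu$ be the eigenvalue of $W(0)$ on the expanding eigenvector of $M$. The corresponding solution has
\[
\log|\psi|=\gamma_0x+ht+(\text{a periodic function of }z),\qquad h=\Re\nu-c\gamma_0 .
\]
Thus $h$ is the temporal growth rate of the Bloch solution. It is harmonic in $\Omega$, and $|\gamma_0\pm h|\le\beta_\pm$ by \eqref{growth}.

As $|\lambda|\to\infty$, the eigenvector of $W(z)$ with eigenvalue $\nu\sim-i(1+c)\lambda/4$ has $n\to(0,0,1)$, uniformly in $z$. As $\lambda\to0$, the eigenvector with $\nu\sim-i(1-c)/(4\lambda)$ has $n\to(\sin f,0,\cos f)$. By \eqref{growth}, these solutions grow in $x$. Hence $\Omega$ contains half-discs about $0$ and $\infty$, and these are the expanding branches there. Averaging \eqref{growth} also gives
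\begin{equation}\label{cosf}
\langle\cos f\rangle=\lim_{\kappa\to\infty}2\kappa(\gamma_0-h)(i\kappa).
\end{equation}

\begin{lemma}\label{dirichlet}
For every periodic traveling wave,
\begin{equation}\label{gap}
\mu_*-\langle\cos f\rangle=\frac4\pi\iint_\Omega|\nabla(h-H_*)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $d=h-H_*$ and $g=\gamma_0+h=\ell_+^*+d$. We have $|d|\le2\min(\beta_+,\beta_-)$. By reflection in the real axis, $d$ and $\ell_+^*$ are harmonic across $0$. At infinity,
\[
d=a\Im(-1/\lambda)+O(|\lambda|^{-2}),\qquad \ell_+^*=\tfrac12\Im\lambda+O(|\lambda|^{-1}).
\]
By \eqref{mustar} and \eqref{cosf}, $2a=\mu_*-\langle\cos f\rangle$.

The set $\Sigma$ stays away from $0$ and $\infty$. It is therefore a finite union of analytic arcs, which meet each other and the real axis at positive angles. At the finitely many endpoints and junctions, $\gamma_0$ and $g$ have at worst square-root singularities. Also $\ell_+^*$ vanishes on the arcs and is bounded by $2\gamma_0$. All the gradients are thus $O(\mathrm{dist}^{-1/2})$ near these points, and Green's identities apply.

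Let $\oint$ denote integration over both sides of $\Sigma$, with $\partial_n$ the normal derivative into $\Omega$. Across an arc the expanding and contracting Bloch solutions are exchanged, so $g$ continues harmonically to $-g$. On the two sides, $g$ therefore has opposite values and equal normal derivatives. Hence $\oint g\,\partial_ng=0$. Since $g=d$ on $\Sigma$,
\[
\iint_\Omega|\nabla d|^2=-\oint d\,\partial_nd=\oint d\,\partial_n\ell_+^*=\frac{\pi a}2 .
\]
The last equality is Green's second identity for $d$ and $\ell_+^*$, with $\pi a/2$ coming from a large semicircle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The limits $\mu_\eps$ and $\mu_*$ exist by Theorem~\ref{relax} and Proposition~\ref{weak}.

\emph{Rotational waves.} Let $J\subset i\R_+$ be the segment on which $w\in i[-\sqrt b,\sqrt b]$. In its interior $W(0)$ is real with nonzero imaginary eigenvalues. The real matrix $M$ commutes with it and so has unimodular eigenvalues. Thus $J\subset\Sigma$.

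On $\C_+\setminus J$ take the holomorphic branch $\nu=-\frac i4(1+c)w\sqrt{1+b/w^2}$. Let $\rho$ be the eigenvalue of $M$ on the corresponding eigenline of $W(0)$, and put $\chi=L^{-1}\log|\rho|$. Then $\chi$ is harmonic in $\C_+\setminus J$, and $|\chi|=\gamma_0$. Near $\infty$ we have $\chi>0$. Near $0$ we have $\nu\sim-is(1-c)/(4\lambda)$, so $\chi$ has the sign of $s$ there.

If $c^2<1$, the minimum principle gives $\chi>0$ on $\C_+\setminus J$, so $\Sigma=J$. On $J$ we have $\Re\nu=\gamma_0=0$, hence $h=0$. The maximum principle gives $h=H_*$, which proves (a).

If $c^2>1$, then $\chi$ has opposite signs near $0$ and $\infty$. The unbounded component of $\Omega$ is therefore bounded away from $0$. By \eqref{sep} and \eqref{mustar}, $\mu_*=0$. By \eqref{pend}, $\langle\cos f\rangle$ is a positive multiple of
\[
\int_0^{2\pi}\frac{\cos f\,df}{\sqrt{E-1+\cos f}},
\]
which is negative. This proves (b).

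\emph{Librational waves.} By Lemma~\ref{dirichlet} it suffices to exclude $h=H_*$. Suppose that this holds. Then $\Re\nu=h+c\gamma_0$ vanishes on $\Sigma$. By \eqref{nu}, $w$ is real on $\Sigma$, so $\Sigma$ lies on the circle $|\lambda|=r$.

The function $\nu^2$ has zeros in $\C_+$. At these points $W(0)$ is nilpotent, and it is nonzero because $f'\not\equiv0$. The commuting matrix $M$ then has trace $\pm2$. Thus $\Sigma$ is not empty and contains an arc of the circle.

In $\C_+\cap\{|\lambda|>r\}$, the function $\ell_+^*(\lambda)-\ell_+^*(r^2/\bar\lambda)$ is harmonic, vanishes on the boundary, and equals $\frac12\Im\lambda+O(|\lambda|^{-1})$. It is therefore $\frac12\Im(\lambda+r^2/\lambda)$, whose radial derivative on the circle is positive. So the normal derivatives of $\ell_+^*$ on the two sides of the arc differ. But $\ell_+^*=\gamma_0+h$, and we saw in the proof of Lemma~\ref{dirichlet} that these derivatives are equal. This contradiction proves (c).
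\end{proof}

\section{Some Explicit Results for Uniform Waves}\label{s5}

Spatially uniform solutions are pendulum motions, and they are the infinite-speed limits of the superluminal waves. For them the Dirichlet problem can be solved in closed form. In the rotating case we can also find the mean frequency, which is the mean voltage when \eqref{sg} models a Josephson junction.

\begin{proposition}
Let $(u_0,v_0)$ be constant, with $E=\frac12v_0^2+1-\cos u_0>0$.
\begin{enumerate}
\item[(i)] If $E\le2$, then $\mu_*=1-E/2$. If $E\ge2$, then $\mu_*=0$.
\item[(ii)] If $E>2$ and $v_0>0$, there are deterministic numbers $\omega(\eps)$, tending to zero with $\eps$, such that almost surely
\[
\limsup_{T\to\infty}\Big|\frac{u(0,T)}T-\sqrt{2E-4}\,\Big|\le\omega(\eps).
\]
\end{enumerate}
\end{proposition}

Thus an oscillating pendulum ends with exactly half of its energy in potential form. A rotating pendulum slows to the speed it originally had at the top of its orbit.

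\begin{proof}
The coefficient matrix of \eqref{xeq} is constant, and its square is
\[
-\tfrac1{16}\big((\lambda+\lambda^{-1})^2+2E-4\big)I .
\]

(i) If $E\ge2$, then $\Sigma$ contains the unit semicircle, and \eqref{sep} gives $\mu_*=0$. If $E\le2$, then $\Sigma$ lies on that semicircle. The inversion $\lambda\mapsto1/\bar\lambda$ preserves $\gamma_0$ and exchanges $\beta_\pm$. By uniqueness, $H_*$ is odd under it and so vanishes on the semicircle. Outside the semicircle it follows that $H_*=\frac14\Im(\lambda+\lambda^{-1})$. Now insert $\gamma_0(i\kappa)=\frac14((\kappa-\kappa^{-1})^2+4-2E)^{1/2}$ in \eqref{mustar}.

(ii) By \eqref{lip} and d'Alembert's formula it suffices to consider the transports $K_\pm$ of the triangle with apex $(x,t)=(0,T)$, for large $T$. For $\lambda=i\kappa$, let $\alpha_\pm(\kappa)$ be the total angle through which a real solution turns along the side belonging to $K_\pm$. Changing the initial direction changes such an angle by less than $\pi$.

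It follows that the spatial rotation number $\vartheta_\eps(\kappa)$ exists, and that it lies within $\pi/m$ of the mean rotation rate over $[0,m]$. Hence $\vartheta_\eps\to\vartheta_0$ as $\eps\to0$. Near $\kappa=1$ we have $\vartheta_0(\kappa)=\frac14(2E-4-(\kappa-\kappa^{-1})^2)^{1/2}$.

Fix a small $\sigma>0$. Path independence, \eqref{gauge}, \eqref{lax} and $u(-T,0)=o(T)$ give, almost surely,
\begin{gather*}
\alpha_+(1+\sigma)+\alpha_-(1+\sigma)=2T\vartheta_\eps(1+\sigma)+o(T),\\
\alpha_+(\sigma)=\tfrac12u(0,T)+O(\sigma T)+o(T),\qquad \alpha_-(1/\sigma)=O(\sigma T)+O(1).
\end{gather*}

On an interval of values of $\kappa$, the oscillation of $\alpha_\pm$ is at most $\pi N+O(1)$, where $N$ is the number of zeros there of any chosen entry of $K_\pm(i\kappa)$. For a disc centered on the imaginary axis, choose an entry of modulus at least $\frac12$ at the center. By Jensen's formula, the number of its zeros in a concentric disc, smaller by the factor $q<1$, is at most $(\sup\log\|K_\pm\|+\log2)/\log(1/q)$.

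With \eqref{lip}, this bounds the oscillation of $\alpha_+$ on $[1-\sigma,1+\sigma]$ by $CT/\log(1/\sigma)+O(1)$. By \eqref{sep}, $\ell_+^*=0$ for $|\lambda|<1$ and $\ell_-^*=0$ for $|\lambda|>1$. Use \eqref{L1}, Proposition~\ref{weak} and compactness, with a finite covering by discs. They show that the oscillations of $\alpha_+/T$ on $[\sigma,1-\sigma]$ and of $\alpha_-/T$ on $[1+\sigma,1/\sigma]$ tend to zero as $T\to\infty$ and then $\eps\to0$.

Combining these estimates and finally letting $\sigma\to0$, we find that $u(0,T)/T$ approaches $4\vartheta_0(1)=\sqrt{2E-4}$. The limit \eqref{L1} was taken along integers, but by \eqref{lip} it holds for real $T$ as well.
\end{proof}

\section*{Appendix: Proof of Lemma~\ref{dom}}

We use $(\xi,\eta)$ as the arguments of $u$ and write $V(\xi,\eta)=-\cos u(\xi,\eta)$. Under an auxiliary measure $\PP_0$, let $A$ and $B$ be independent Brownian motions of variance $\eps^2$ per unit length. On $[0,\tau]^2$ solve the Goursat problem
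\[
u(\xi,\eta)=u_*+A(\xi)+B(\eta)+\int_0^\xi\!\!\int_0^\eta\sin u .
\]
Define the bounded processes
\begin{gather*}
q_1(s)=\int_0^s\sin u(s,\eta)\,d\eta,\qquad q_2(s)=\int_0^s\sin u(\xi,s)\,d\xi,\\
q_3(s)=\int_0^\tau\sin u(\xi,s)\,d\xi .
\end{gather*}
Put $\tilde A=A+\int q_1$ and $\tilde B=B+\int q_2$. For $\xi\ge\eta$,
\[
u(\xi,\eta)=u_*+\tilde A(\xi)+\tilde B(\eta)-\iint_{\eta<\eta'<\xi'<\xi}\sin u .
\]
This is d'Alembert's equation for the data
\[
u|_{t=0}=u_*+(\tilde A+\tilde B)(x/2),\qquad G=(\tilde A-\tilde B)(x/2).
\]
These data are free exactly when $\tilde A,\tilde B$ are independent Brownian motions of variance $\eps^2$. Also $\hat B=B+\int q_3$.

Set
\begin{gather*}
I_1=\int_0^\tau\big(q_1\,dA+\tfrac12q_1^2\,ds\big),\\
I_j=\int_0^\tau\big(q_j\,dB+\tfrac12q_j^2\,ds\big),\qquad j=2,3 .
\end{gather*}
The processes $q_1,q_2$ are adapted to the joint filtration of $(A,B)$. By Girsanov's theorem, the data are free under $\PP_1=e^{-(I_1+I_2)/\eps^2}\PP_0$. The process $q_3$ is adapted to the filtration of $B$ enlarged by the whole path $A$. Hence $(A,\hat B)$ has law $\mathbb W$ under $\PP_2=e^{-I_3/\eps^2}\PP_0$. The integrands are continuous, so the It\^o integrals are limits of Riemann sums and do not depend on which of these filtrations is used.

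Condition on $B$ and fix $\eta$. Then $du=dA+q\,d\xi$, where $q(\xi,\eta)=\int_0^\eta\sin u(\xi,\eta')\,d\eta'$. It\^o's formula gives
\[
dV=\sin u\,dA+q\,q_\eta\,d\xi+\tfrac12\eps^2\cos u\,d\xi .
\]
Integrate over $\eta\le\xi\le\tau$ and then over $\eta$, using $q(s,s)=q_1(s)$. This yields the first identity below. The other two follow in the same way with $\xi$ and $\eta$ exchanged:
\begin{align*}
I_1&=\int_0^\tau\big(V(\tau,s)-V(s,s)\big)\,ds-\frac{\eps^2}2\iint_{\eta<\xi}\cos u,\\
I_2&=\int_0^\tau\big(V(s,\tau)-V(s,s)\big)\,ds-\frac{\eps^2}2\iint_{\xi<\eta}\cos u,\\
I_3&=\int_0^\tau\big(V(s,\tau)-V(s,0)\big)\,ds-\frac{\eps^2}2\iint_{[0,\tau]^2}\cos u .
\end{align*}
The area integrals cancel in the combination
\[
I_1+I_2-I_3=\int_0^\tau\big(V(\tau,s)+V(s,0)-2V(s,s)\big)\,ds,
\]
whose modulus is at most $4\tau$. Therefore $\PP_1\le e^{4\tau/\eps^2}\PP_2$, which is the assertion. \qed

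\end{document}
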